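\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\TC}{\operatorname{TC}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Optimal uniqueness theorems for harmonic and minimal disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two distinct weakly harmonic maps from the unit disk into a closed manifold of sectional curvature at most $\kappa$, with the same boundary values, have total energy at least $4\pi/\kappa$, and that energy convexity holds below $2\pi/\kappa$. For Plateau's problem we show that a minimal disk in $\R^n$ with $\int|K|\le 2\pi$ is stable, which answers a question of Barbosa and do Carmo. As a consequence, a smooth Jordan curve in $\R^n$ of total curvature at most $4\pi$ bounds exactly one minimal disk. This extends Nitsche's uniqueness theorem to arbitrary codimension. All of these thresholds are optimal.
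\end{abstract}

\maketitle

\section{Introduction}

Let $B_1\subset\R^2=\C$ be the unit disk and let $\cN\subset\R^n$ be a smooth closed submanifold with second fundamental form $\II$. A map $u\in W^{1,2}(B_1,\cN)$ is \emph{weakly harmonic} if it is a critical point of
\begin{equation}
E(u)=\frac12\int_{B_1}|\nabla u|^2,
\end{equation}
that is, if $\Delta u=\II_u(\nabla u,\nabla u)$ in the sense of distributions. Two classical conformally invariant boundary value problems are attached to $E$. In the Dirichlet problem one prescribes the trace of $u$. In Plateau's problem one prescribes only the curve which the trace parametrizes. This paper determines optimal conditions under which each problem has just one solution.

Weakly harmonic maps are smooth in $B_1$ by the work of H\'elein \cite{He}, and Rivi\`ere \cite{Ri} extended the regularity theory to all conformally invariant Lagrangians of quadratic growth. Uniqueness fails in general \cite{BC}. For small energy it follows from a theorem of Colding and Minicozzi.

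\begin{theorem}[\cite{CM}]\label{CMthm}
There is $\varepsilon_0=\varepsilon_0(\cN)>0$ such that every weakly harmonic map $u$ with $E(u)\le\varepsilon_0$ satisfies $E(v)-E(u)\ge\frac14\int_{B_1}|\nabla v-\nabla u|^2$ for all $v\in W^{1,2}(B_1,\cN)$ with the same trace as $u$.
\end{theorem}

Lamm and Lin \cite{LL} derived this from a Hardy space estimate for $|\nabla u|^2$. Versions with a free boundary were proved in \cite{LP,LSZ}, and a version for $H$-surfaces in \cite{CLZ}. All these results are perturbative, and their thresholds have no geometric meaning. The situation is different if one restricts the image instead of the energy. If $\cN$ has sectional curvature at most $\kappa$, then J\"ager and Kaul \cite{JK} proved uniqueness among maps into a regular geodesic ball of radius less than $\pi/(2\sqrt\kappa)$, and this radius is optimal. Our first theorem is the counterpart of that result for the energy.

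\begin{theorem}\label{main1}
Let $\cN$ have sectional curvature at most $\kappa$, where $\kappa>0$. Let $u,v\in W^{1,2}(B_1,\cN)$ have the same trace, and let $u$ be weakly harmonic.
\begin{enumerate}
\item If $v$ is weakly harmonic and $v\ne u$, then
\begin{equation}\label{cover}
E(u)+E(v)\ge\frac{4\pi}{\kappa}.
\end{equation}
\item If $E(u)\le2\pi/\kappa$, then $E(u)\le E(v)$.
\item If $E(u)\le\varepsilon<2\pi/\kappa$, then there is $c=c(\cN,\kappa,\varepsilon)>0$ such that
\begin{equation}\label{convex}
E(v)-E(u)\ge c\int_{B_1}|\nabla v-\nabla u|^2 .
\end{equation}
\end{enumerate}
\end{theorem}

The thresholds depend on neither the injectivity radius, the topology nor the embedding of $\cN$, and the trace need not be continuous.

\begin{remark}
Let $\cN=S^2=\C\cup\{\infty\}$ be the unit sphere and let $R>0$. The harmonic maps $u=Rz$ and $v=R/\bar z$ agree on $\partial B_1$ and cover complementary caps. They give equality in \eqref{cover} for every $R$. Taking $R\downarrow1$ and $R=1$ shows that the thresholds in (2) and (3) are optimal. These are the solutions of Brezis and Coron \cite{BC}, and it was shown in \cite{GHHLW} that their trace admits no others. Inequality \eqref{cover} is an analogue for harmonic maps of the sphere covering inequality of Gui and Moradifam \cite{GM} for Liouville's equation.
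\end{remark}

We turn to Plateau's problem. Let $\Gamma\subset\R^n$ be a smooth Jordan curve with total curvature $\TC(\Gamma)=\int_\Gamma k\,dl$. A \emph{minimal disk spanning $\Gamma$} is a continuous map $F:\overline{B_1}\to\R^n$ which is harmonic and weakly conformal in $B_1$ and maps $\partial B_1$ homeomorphically onto $\Gamma$. We identify two such maps if they differ by a conformal or anticonformal automorphism of $B_1$. At least one exists by the theorem of Douglas and Rad\'o. The basic uniqueness result is the following.

\begin{theorem}[\cite{Ni}]
A real analytic Jordan curve in $\R^3$ with total curvature at most $4\pi$ spans exactly one minimal disk.
\end{theorem}

Nitsche's proof depends on the stability criterion $\int|K|\,dA<2\pi$ of Barbosa and do Carmo \cite{BdC1}, where $K$ is the Gauss curvature. In $\R^n$ the Jacobi operator is a system, and Barbosa and do Carmo obtained stability only for $\int|K|\,dA<4\pi/3$; see \cite{BdC2} and also \cite{HO}. Their question whether $2\pi$ remains the right constant was answered for $n=4$ by Aiolfi, Soret and Ville \cite{ASV}. Ekholm, White and Wienholtz \cite{EWW} proved that for every $n$ the condition $\TC(\Gamma)\le4\pi$ forces minimal surfaces to be embedded. To our knowledge, both the stability criterion and the uniqueness theorem have remained open for general $n$. We prove both.

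\begin{theorem}\label{main2}
For every $n\geq 2$, a smooth Jordan curve in $\R^n$ with total curvature at most $4\pi$ spans exactly one minimal disk.
\end{theorem}

\begin{theorem}\label{main3}
Let $F:\overline{B_1}\to\R^n$ be a smooth conformal minimal immersion, and consider variations that fix the boundary. If $\int|K|\,dA\le2\pi$, then $F$ is stable, and it is strictly stable if the inequality is strict. More generally, if $\int|K|\,dA\le2\pi\ell$ for an integer $\ell\ge1$, then the Morse index of $F$ is at most $\ell-1$.
\end{theorem}

\begin{remark}
Pieces of Enneper's surface show that the constant $2\pi$ is optimal. The constant $4\pi$ is optimal by examples of B\"ohme \cite{Bo}. Theorem \ref{main2} concerns disks only: such a curve may also bound a minimal M\"obius strip \cite{EWW}.
\end{remark}

Each uniqueness proof combines an optimal lower bound for the second variation with a global argument. For harmonic maps the lower bound comes from Bandle's eigenvalue comparison, and the new part is the global argument, which is modelled on Klingenberg's lemma for geodesics \cite{Kl}. For minimal disks the global argument is a continuity method of a familiar kind \cite{TT,Wh}, and the new part is the lower bound. We obtain it by combining Micallef's form of the second variation \cite{Mic} with H\"ormander's $L^2$ method \cite{Ho}.

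Section \ref{heur} explains the two reductions behind the proofs. Section \ref{horm} contains the form of H\"ormander's identity that we need. In Section \ref{pos} we estimate the second variations and prove Theorem \ref{main3}. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{pf1} and \ref{pf2}. Appendix \ref{app} lists the classical results that we use.

\section{Heuristic arguments and motivation}\label{heur}

From now on we scale $\cN$ so that $\kappa=1$. Let $u$ be weakly harmonic, let $v\in W^{1,2}(B_1,\cN)$ have the same trace, and put $\psi=v-u$. Testing the equation with $\psi$ gives
\begin{equation}\label{basic}
2\big(E(v)-E(u)\big)=\int_{B_1}|\nabla\psi|^2-2\int_{B_1}\psi\cdot\II_u(\nabla u,\nabla u).
\end{equation}
The part of $\psi$ normal to $T_u\cN$ is $O(|\psi|^2)$. Hence, as in \cite{CM,LL},
\begin{equation}\label{crude}
2\big(E(v)-E(u)\big)\ge\int_{B_1}|\nabla\psi|^2-C_0\int_{B_1}|\psi|^2|\nabla u|^2,\qquad C_0=C_0(\cN).
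\end{equation}
For a round unit sphere this is an identity with $C_0=1$, and \eqref{convex} reduces to an eigenvalue estimate. For a general target, the curvature controls \eqref{basic} only when $v$ is close to $u$.

To reach distant maps we think of geodesics. A shortest pair of distinct geodesics with common endpoints either contains a conjugate point or closes up smoothly. We will show that a least energy pair of harmonic disks closes up to a harmonic sphere in the same way. The following reflection argument allows us to pass from the larger of the two energies to their sum.

\begin{lemma}\label{reflect}
Let $\varepsilon>0$. Assume that any two weakly harmonic maps with the same trace and with energies less than $\varepsilon$ coincide. Let $u$ be weakly harmonic and let $v\in W^{1,2}(B_1,\cN)$ have the same trace.
\begin{enumerate}
\item If $E(u)<\varepsilon$, then $E(u)\le E(v)$.
\item If $E(u)\ge\varepsilon$, then $E(u)+E(v)\ge2\varepsilon$.
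\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), an energy minimizer with the trace of $u$ is weakly harmonic and has energy less than $\varepsilon$, so it equals $u$.

In case (2), let $0<\varepsilon'<\varepsilon$ and choose $t\in(0,1)$ so that $u|_{B_t}$ has energy $\varepsilon'$. By (1) and scaling, $u|_{B_t}$ is minimizing. Define
\[
w(z)=\begin{cases}u(t^2/\bar z)&\text{for } t^2<|z|<t,\\ v(z/t^2)&\text{for } |z|<t^2.\end{cases}
\]
Then $w\in W^{1,2}(B_t,\cN)$ and $w=u$ on $\partial B_t$. By conformal invariance $w$ has energy $E(u)-\varepsilon'+E(v)$, and this number is at least $\varepsilon'$. Now let $\varepsilon'\uparrow\varepsilon$.
\end{proof}

Next let $F$ be as in Theorem \ref{main3}. The dot denotes the complex bilinear product on $\C^n$, and $\top,\perp$ denote the tangential and normal parts along $F$. Thus $F_{z\bar z}=0$ and $F_z\cdot F_z=0$. Put
\[
\lambda=\log|F_z|^2,\qquad\rho=\lambda_{z\bar z},\qquad\text{so that}\qquad -K\,dA=2\rho\,dx\,dy.
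\]
For a smooth normal field $s$ vanishing on $\partial B_1$, the second variation of area is
\[
Q(s)=\int_{B_1}|(\nabla s)^\perp|^2-|(\nabla s)^\top|^2 .
\]
The same formula extends $Q$ to a Hermitian form on complex normal fields. Formula \eqref{mic} below is taken from \cite{Mic}.

\begin{lemma}\label{second}
We have $|F_{zz}^\perp|^2=e^\lambda\rho$. Every smooth complex normal field $s$ vanishing on $\partial B_1$ satisfies $(s\cdot F_{zz})_{\bar z}=s_{\bar z}^\perp\cdot F_{zz}^\perp$ and
\begin{equation}\label{mic}
\frac14Q(s)=\int_{B_1}|s_{\bar z}^\perp|^2-|s\cdot F_{zz}|^2e^{-\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
For $X\in\C^n$ we have $X^\top=e^{-\lambda}[(X\cdot F_{\bar z})F_z+(X\cdot F_z)F_{\bar z}]$. Since $F_{zz}\cdot F_z=0$, this gives $F_{zz}^\top=\lambda_zF_z$. Together with $|F_{zz}|^2=(e^\lambda)_{z\bar z}$, this proves the first claim.

Differentiating $s\cdot F_z=s\cdot F_{\bar z}=0$ shows that $s_{\bar z}^\top$ is a multiple of $F_z$ and that $s_z^\top=-e^{-\lambda}(s\cdot F_{zz})F_{\bar z}$. The first of these facts gives the formula for $(s\cdot F_{zz})_{\bar z}$. Finally,
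\[
Q(s)=2\int_{B_1}\big(|s_z^\perp|^2-|s_{\bar z}^\top|^2\big)+\big(|s_{\bar z}^\perp|^2-|s_z^\top|^2\big).
\]
The two brackets have the same integral because $\int|s_z|^2=\int|s_{\bar z}|^2$. This proves \eqref{mic}.
\end{proof}

By Lemma \ref{second} and the Cauchy--Schwarz inequality, stability in any codimension would follow from the scalar inequality
\[
\int|f|^2e^{-\lambda}\le\int\frac{|f_{\bar z}|^2}{\lambda_{z\bar z}}\,e^{-\lambda},\qquad f=s\cdot F_{zz}.
\]
This is H\"ormander's estimate. It holds when $f$ is orthogonal to the holomorphic functions, whereas our $f$ only vanishes on $\partial B_1$. The remedy is to extend $f$ by zero and to replace $\lambda$ by the logarithmic potential of the curvature. When $\int|K|\,dA\le2\pi$, no nonzero entire function is square integrable for the new weight, so the orthogonality condition is empty.

\section{H\"ormander's identity}\label{horm}

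Let $\rho\ge0$ be a bounded measurable function on $\C$ which vanishes outside $B_1$. Define
\begin{equation}\label{pot}
m=\frac1\pi\int_\C\rho,\qquad\phi(z)=\frac1\pi\int_\C\rho(\zeta)\log|z-\zeta|^2\,d\zeta,
\end{equation}
where $d\zeta$ is Lebesgue measure. Then $\phi\in W^{2,p}_{loc}(\C)$ for all $p<\infty$ and $\phi_{z\bar z}=\rho$. At infinity, $e^\phi=O(|z|^{2m})$ and $\phi_{\bar z}=m/\bar z+O(|z|^{-2})$. The next lemma is the identity behind the method of \cite{Ho}. We prove it directly, since we need the remainder term and the endpoint $m=\ell$.

\begin{lemma}\label{identity}
Let $\ell\ge1$ be an integer with $m\le\ell$. Let $f:\C\to\C$ be Lipschitz and vanish outside $B_1$, and assume that
\begin{equation}\label{moments}
\int_\C\bar z^{\,j}fe^{-\phi}=0\qquad\text{for }0\le j\le\ell-2.
\end{equation}
(There is no condition if $\ell=1$.) Then there is $g\in C^1(\C)$ with $g=O(|z|^{2m-\ell})$ at infinity such that $f=\phi_zg-g_z$ and
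\begin{equation}\label{BK}
\int_\C|f|^2e^{-\phi}=\int_\C f_{\bar z}\,\bar g\,e^{-\phi}=\int_\C\big(\rho|g|^2+|g_{\bar z}|^2\big)e^{-\phi}.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
G(z)=-\frac1\pi\int_\C\frac{f(\zeta)e^{-\phi(\zeta)}}{\bar z-\bar\zeta}\,d\zeta,\qquad g=e^\phi G.
\]
Then $G,g\in W^{2,p}_{loc}$ for all $p<\infty$, and $G_z=-fe^{-\phi}$. This is the relation $f=\phi_zg-g_z$, and one integration by parts gives the first equality in \eqref{BK}.

Outside $B_1$ the function $G$ is antiholomorphic, and \eqref{moments} gives $G=c\bar z^{-\ell}+O(|z|^{-\ell-1})$ for some $c\in\C$. Therefore $g=O(|z|^{2m-\ell})$ and
\begin{equation}\label{decay}
g_{\bar z}=e^\phi(G_{\bar z}+\phi_{\bar z}G)=e^\phi\big((m-\ell)c\,\bar z^{-\ell-1}+O(|z|^{-\ell-2})\big).
\end{equation}
Differentiating $f=\phi_zg-g_z$ yields
\[
f_{\bar z}=\rho g-e^\phi\big(e^{-\phi}g_{\bar z}\big)_z .
\]
Multiply by $\bar ge^{-\phi}$ and integrate by parts over $B_R$. By \eqref{decay}, the boundary term is bounded by
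\[
C\int_{\partial B_R}|G||g_{\bar z}|\le C(\ell-m)R^{2m-2\ell}+CR^{2m-2\ell-1}.
\]
This tends to zero as $R\to\infty$, both for $m<\ell$ and for $m=\ell$. The second equality in \eqref{BK} follows.
\end{proof}

\section{Hidden positivity of the second variation}\label{pos}

\subsection{A global formula for minimal disks}

Let $F,\lambda,\rho$ be as in Section \ref{heur}. Extend $\rho$ by zero and define $m,\phi$ by \eqref{pot}. Thus $2\pi m=\int|K|\,dA$. The function $\lambda-\phi$ is harmonic in the simply connected domain $B_1$ and belongs to $C^{1,\alpha}(\overline{B_1})$. Hence $\lambda-\phi=h+\bar h$ for some holomorphic $h\in C^1(\overline{B_1})$. For a smooth complex normal field $s$ vanishing on $\partial B_1$, set
\[
a=e^{-h}F_{zz}^\perp,\qquad f=s\cdot a,
\]
and extend $f$ by zero to a Lipschitz function on $\C$. Lemma \ref{second} becomes
\begin{equation}\label{gauged}
|a|^2=e^\phi\rho,\qquad f_{\bar z}=s_{\bar z}^\perp\cdot a,\qquad\frac14Q(s)=\int_{B_1}|s_{\bar z}^\perp|^2-|f|^2e^{-\phi}.
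\end{equation}

\begin{proposition}\label{squares}
Assume that $m\le\ell$ and that $f$ satisfies \eqref{moments}. With $g$ as in Lemma \ref{identity},
\begin{equation}\label{sos}
\frac14Q(s)=\int_{B_1}\big|s_{\bar z}^\perp-e^{-\phi}g\,\bar a\big|^2+\int_\C|g_{\bar z}|^2e^{-\phi}.
\end{equation}
\end{proposition}

\begin{proof}
Expand the square and use \eqref{gauged}. The right hand side of \eqref{sos} equals
\[
\int_{B_1}|s_{\bar z}^\perp|^2-2\operatorname{Re}\int_\C f_{\bar z}\,\bar g\,e^{-\phi}+\int_\C\big(\rho|g|^2+|g_{\bar z}|^2\big)e^{-\phi}.
\]
By \eqref{BK}, this is $\int_{B_1}|s_{\bar z}^\perp|^2-|f|^2e^{-\phi}$.
\end{proof}

The case of equality can be read off from \eqref{sos}. We write $z=re^{i\theta}$.

\begin{lemma}\label{equality}
Assume that $m\le1$ and that $Q(s)=0$ for a smooth real normal field $s\not\equiv0$ vanishing on $\partial B_1$. Then $m=1$, and $F_{\theta\theta}^\perp$ does not vanish identically on $\partial B_1$.
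\end{lemma}

\begin{proof}
We use \eqref{sos} with $\ell=1$. It shows that $s_{\bar z}^\perp=e^{-\phi}g\bar a$ on $\overline{B_1}$ and that $g$ is entire. By its growth, $g$ is a polynomial of degree at most one. If $g\equiv0$ or $m=0$, then $s_{\bar z}^\perp=0$. Since $s$ is real, it is then parallel, and so $s\equiv0$. Thus $g\not\equiv0$ and $m>0$.

For $|z|\ge1$ we have $g_z=\phi_zg$. Letting $z\to\infty$ gives $\deg g=m$, so $m=\deg g=1$. The same equation shows that the zero of $g$ lies in $B_1$.

On $\partial B_1$ put $q=z^2F_{zz}^\perp$. There $F_{\theta\theta}^\perp=-2\operatorname{Re}q$ and $s_{\bar z}^\perp=\frac z2s_r$. Hence
\begin{equation}\label{bdry}
s_r=2e^{-\phi}\big(zge^{-\bar h}\big)\,\bar q\qquad\text{on }\partial B_1.
\end{equation}
The holomorphic map $F_z\wedge F_{zz}$ vanishes exactly where $F_{zz}^\perp$ does. Since $m>0$, it is not identically zero, so it cannot vanish on a boundary arc. Thus $q\ne0$ on a dense subset of $\partial B_1$.

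Suppose that $\operatorname{Re}q\equiv0$. As $s_r$ is real, \eqref{bdry} shows that $zge^{-\bar h}$ is purely imaginary on $\partial B_1$. But this function has no zeros on $\partial B_1$ and has winding number two, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $m\le\ell$, and suppose that $Q$ is negative definite on a real $\ell$-dimensional space of smooth normal fields vanishing on $\partial B_1$. Then $Q$ is negative definite on the complexification. The complexification contains a nonzero $s$ satisfying the $\ell-1$ complex linear conditions \eqref{moments}, and this contradicts \eqref{sos}. So the index is at most $\ell-1$.

In particular $F$ is stable if $m\le1$. If it is not strictly stable, then the Jacobi operator has a smooth nonzero Dirichlet null field, and Lemma \ref{equality} gives $m=1$.
\end{proof}

\begin{corollary}\label{strict}
If $\Gamma\subset\R^n$ is a smooth Jordan curve with $\TC(\Gamma)\le4\pi$, then every minimal disk spanning $\Gamma$ is smoothly embedded and strictly stable.
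\end{corollary}

\begin{proof}
The disk is smoothly embedded by Theorem \ref{EWWthm}. Let $k_g$ be the geodesic curvature of its boundary. The Gauss--Bonnet formula gives
\[
2\pi m=\int_\Gamma k_g\,dl-2\pi\le\TC(\Gamma)-2\pi\le2\pi .
\]
So the disk is stable. If $m=1$, then $k_g=k$ along $\Gamma$, and hence $F_{\theta\theta}^\perp\equiv0$ on $\partial B_1$. By Lemma \ref{equality}, there is therefore no nonzero null field in either of the cases $m<1$ and $m=1$.
\end{proof}

\subsection{A local estimate for harmonic maps}

Throughout this subsection we fix $\varepsilon<2\pi$, and constants may depend on $\cN$ and $\varepsilon$. A nonconstant harmonic map $U:S^2\to\cN$ is a branched minimal immersion \cite{SU}, and its Gauss curvature is at most one. The Gauss--Bonnet formula therefore gives
\begin{equation}\label{gap}
E(U)\ge4\pi .
\end{equation}

\begin{lemma}\label{density}
There are $C,\vartheta>0$ such that every weakly harmonic $u:B_1\to\cN$ with $E(u)\le\varepsilon$ satisfies
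\begin{equation}\label{grad}
|\nabla u(z)|\le\frac{C}{1-|z|^2}
\end{equation}
and
\begin{equation}\label{eig}
(1+\vartheta)\int_{B_1}|\nabla u|^2\zeta^2\le\int_{B_1}|\nabla\zeta|^2\qquad\text{for all }\zeta\in W^{1,2}_0(B_1).
\end{equation}
\end{lemma}

\begin{proof}
By M\"obius invariance it suffices to prove \eqref{grad} at $z=0$. Suppose that $|\nabla u_j(0)|\to\infty$. Rescaling at a maximum point of $(\frac12-|z|)|\nabla u_j|$ gives in the limit a nonconstant harmonic map $\R^2\to\cN$ of energy at most $\varepsilon$. This map extends to $S^2$ by \cite{SU}, contradicting \eqref{gap}.

Let $e=\frac12|\nabla u|^2=2|u_z|^2$, and let $D$ be the covariant derivative along $u$. Since $|u_x\wedge u_y|\le e$, Bochner's formula gives $\Delta e\ge|Ddu|^2-2e^2$. Since $D_{\bar z}u_z=0$, we also have
\[
|\nabla e|^2\le16|u_z|^2|D_zu_z|^2=e\,|Ddu|^2 .
\]
For every $\tau>0$ it follows that
\[
\Delta\log(e+\tau)\ge-\frac{2e^2}{e+\tau}\ge-2(e+\tau).
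\]
Thus the metric $(e+\tau)|dz|^2$ has Gauss curvature at most one, and its area is at most $\varepsilon+\pi\tau$. Apply Theorem \ref{bandle} on $B_t$ with $t<1$, and let $\tau\to0$. We obtain \eqref{eig} for compactly supported $\zeta$, and then for all $\zeta$ by approximation.
\end{proof}

We measure the distance between two maps in a M\"obius invariant way. Let $d\mu=(1-|z|^2)^{-2}dx\,dy$ and
\[
\sigma(\psi)=\sup_M\int_{B_{1/2}}|\psi\circ M|^2\,d\mu,
\]
where $M$ ranges over the M\"obius transformations of $B_1$. The combination of \eqref{grad} with Hardy's inequality that we use below also appears in \cite{LP,LSZ}.

\begin{proposition}\label{local}
There are $c,\delta>0$ with the following property. Let $u$ be weakly harmonic with $E(u)\le\varepsilon$, and let $v\in W^{1,2}(B_1,\cN)$ have the same trace. If $\sigma(v-u)\le\delta$, then \eqref{convex} holds.
\end{proposition}

\begin{proof}
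Let $P(p)$ be the orthogonal projection onto $T_p\cN$. Write $P=P(u)$, $P^\perp=\mathrm{Id}-P$, $\II=\II_u$ and
\[
\psi=v-u,\qquad\xi=P\psi,\qquad\eta=P^\perp\psi,\qquad\mathcal R=|\psi|^3|\nabla u|^2+|\psi|^2|\nabla u||\nabla\psi| .
\]
The maps $\psi,\xi$ are bounded and lie in $W^{1,2}_0$. Since $\cN$ is compact, Taylor's formula gives
\begin{equation}\label{taylor}
\eta=\tfrac12\II(\xi,\xi)+O(|\psi|^3),\qquad P(v)-P(u)=dP_u(\xi)+O(|\psi|^2).
\end{equation}

We estimate the two parts of $\nabla\psi$ separately. From $P\eta=0$ we get $P\nabla\eta=-(\nabla P)\eta=O(|\psi|^2|\nabla u|)$, and so
\begin{equation}\label{tan}
|P\nabla\psi|^2\ge|P\nabla\xi|^2-C\mathcal R .
\end{equation}
For the normal part, \eqref{taylor} yields
\[
P^\perp\partial_i\psi=P^\perp\big(P(v)-P(u)\big)\partial_iv=\II(\xi,\partial_iu)+O\big(|\psi||\nabla\psi|+|\psi|^2|\nabla u|\big).
\]
The inequality $|X+Y|^2\ge|X|^2-2|X||Y|$ then gives
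\begin{equation}\label{nor}
|P^\perp\nabla\psi|^2\ge\sum_i|\II(\xi,\partial_iu)|^2-C\mathcal R .
\end{equation}
By the Gauss equation and the curvature bound,
\[
\II(\xi,\xi)\cdot\II(\partial_iu,\partial_iu)-|\II(\xi,\partial_iu)|^2\le|\xi|^2|\partial_iu|^2 .
\]
Insert \eqref{taylor}--\eqref{nor} into \eqref{basic}. Using $|P\nabla\xi|\ge|\nabla|\xi||$, inequality \eqref{eig}, and $|\psi|^2-|\xi|^2=O(|\psi|^4)$, we find
\begin{align*}
2\big(E(v)-E(u)\big)&\ge\int_{B_1}|P\nabla\x i|^2-|\xi|^2|\nabla u|^2-C\mathcal R\\
&\ge\vartheta\int_{B_1}|\psi|^2|\nabla u|^2-C\int_{B_1}\mathcal R .
\end{align*}
By \eqref{grad}, the Cauchy--Schwarz inequality and Lemma \ref{hardy}, we have $\int\mathcal R\le C\sigma(\psi)^{1/2}\int|\nabla\psi|^2$. Multiply the last display by $C_0/\vartheta$ and add \eqref{crude}. The result is
\[
2\Big(1+\frac{C_0}{\vartheta}\Big)\big(E(v)-E(u)\big)\ge\big(1-C\sigma(\psi)^{1/2}\big)\int_{B_1}|\nabla\psi|^2,
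\]
and the claim follows for small $\delta$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{pf1}

Let $\mathcal P$ be the set of pairs $(u,v)$ of distinct weakly harmonic maps with the same trace, and let
\[
\varepsilon_*=\inf_{(u,v)\in\mathcal P}\max\{E(u),E(v)\}\in[0,\infty].
\]
We first prove that $\varepsilon_*\ge2\pi$. In Steps 1--3 we assume, for a contradiction, that $\varepsilon_*<\varepsilon<2\pi$.

\medskip\noindent\emph{Step 1: the infimum is attained.}
Let $(u_j,v_j)\in\mathcal P$ be a minimizing sequence with $E(v_j)\le E(u_j)\le\varepsilon$. Inequality \eqref{convex} fails for these pairs, so Proposition \ref{local} gives $\sigma(v_j-u_j)>\delta$. After composing both maps with a M\"obius transformation, we have
\begin{equation}\label{apart}
\int_{B_{1/2}}|v_j-u_j|^2\,d\mu\ge\delta .
\end{equation}
Along a subsequence, $u_j\to u$ and $v_j\to v$ weakly in $W^{1,2}$ and strongly in $L^2$. By \eqref{grad} and elliptic estimates the convergence is locally smooth, so $u$ and $v$ are harmonic. They have the same trace, and they are distinct by \eqref{apart}. By lower semicontinuity, $(u,v)$ attains $\varepsilon_*$. In particular $\varepsilon_*>0$.

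Lemma \ref{reflect} applies with the constant $\varepsilon_*$. Part (2), applied to the map of larger energy in a pair, shows that
\begin{equation}\label{sum}
E(u')+E(v')\ge2\varepsilon_*\qquad\text{for all }(u',v')\in\mathcal P .
\end{equation}
Hence $E(u)=E(v)=\varepsilon_*$. Another application of part (2) shows that $u$ and $v$ are energy minimizers.

\medskip\noindent\emph{Step 2: $u$ and $v$ are isolated minimizers.}
Suppose that minimizers $w_j$ with the trace of $u$ converge to $u$ in $L^2$. They all have the energy of $u$, so they converge strongly in $W^{1,2}$. Then $\sigma(w_j-u)\to0$ by Lemma \ref{hardy}, and Proposition \ref{local} gives $w_j=u$ for large $j$. The same applies to $v$. We can therefore fix $0<d<\frac12\|u-v\|_{L^2}$ such that the closed $L^2$-balls of radius $d$ about $u$ and $v$ contain no other minimizer with this trace.

\medskip\noindent\emph{Step 3: the pair closes up.}
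Define $U\in W^{1,2}(S^2,\cN)$ by $U(z)=u(z)$ for $|z|<1$ and $U(z)=v(1/\bar z)$ for $|z|>1$. This map is nonconstant, and $E(U)=2\varepsilon_*<4\pi$. By \eqref{gap} it is not weakly harmonic. Let $\pi_{\cN}$ be the nearest point projection. Then there is $\varphi\in C^\infty(S^2,\R^n)$ such that $U_t=\pi_{\cN}(U+t\varphi)$ satisfies
\begin{equation}\label{lower}
E(U_t)<2\varepsilon_*\qquad\text{for small }t>0 .
\end{equation}
On $B_1$ put $\hat u_t(z)=U_t(z)$ and $\hat v_t(z)=U_t(1/\bar z)$. These maps have a common trace, and they converge to $u$ and $v$ in $W^{1,2}$ as $t\to0$.

Let $u_t$ minimize $E$ among all $w\in W^{1,2}(B_1,\cN)$ which have the trace of $\hat u_t$ and satisfy $\|w-u\|_{L^2}\le d$. This class is weakly closed and contains $\hat u_t$ for small $t$. Any weak limit of $u_t$ as $t\to0$ has the trace of $u$, has energy at most $E(u)$, and lies within distance $d$ of $u$. By Step 2 it equals $u$. So $\|u_t-u\|_{L^2}<d$ for small $t$. The constraint is then inactive, and $u_t$ is weakly harmonic.

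Construct $v_t$ in the same way. The choice of $d$ gives $u_t\ne v_t$, so $(u_t,v_t)\in\mathcal P$. On the other hand, \eqref{lower} gives
\[
E(u_t)+E(v_t)\le E(\hat u_t)+E(\hat v_t)=E(U_t)<2\varepsilon_*,
\]
which contradicts \eqref{sum}.

We conclude that $\varepsilon_*\ge2\pi$. Lemma \ref{reflect} now applies with the constant $2\pi$, and it yields parts (1) and (2) of the theorem.

\medskip\noindent\emph{Step 4: energy convexity.}
Fix any $\varepsilon<2\pi$. By \eqref{crude}, it suffices to find $c>0$ such that
\[
E(v)-E(u)\ge c\int_{B_1}|v-u|^2|\nabla u|^2
\]
for all $u,v$ as in part (3). Suppose that there is no such $c$. Then for each $j$ there is a weakly harmonic $u_j$ with $E(u_j)\le\varepsilon$ such that the conformally invariant functional
\[
E_j(v)=E(v)-\frac1j\int_{B_1}|v-u_j|^2|\nabla u_j|^2
\]
has infimum less than $E(u_j)$ among maps with the trace of $u_j$. By the direct method and dominated convergence, the infimum is attained at some $v_j$. Since $\cN$ is bounded, $E(v_j)\le\varepsilon+C/j$. By \eqref{eig},
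\[
E(v_j)-E(u_j)<\frac1j\int_{B_1}|\nabla v_j-\nabla u_j|^2 .
\]
For large $j$, Proposition \ref{local} therefore gives $\sigma(v_j-u_j)>\delta$. As in Step 1, we arrange \eqref{apart} and pass to weak limits $u\ne v$. They have the same trace and energies at most $\varepsilon$, and $u$ is harmonic.

The Euler--Lagrange equation of $E_j$ is
\[
\Delta v_j-\II_{v_j}(\nabla v_j,\nabla v_j)=-\frac2j\,|\nabla u_j|^2P(v_j)(v_j-u_j).
\]
By \eqref{grad}, the right hand side tends to zero locally uniformly. Hence $v$ is weakly harmonic by Theorem \ref{weak}. So $(u,v)\in\mathcal P$, which contradicts $\varepsilon_*\ge2\pi$. This proves part (3). \qed

\section{Proof of Theorem \ref{main2}}\label{pf2}

Let $\mathcal C^n$ be the set of smooth embeddings $\gamma:\partial B_1\to\R^n$ with $\TC(\gamma)\le4\pi$, endowed with the $C^\infty$ topology. Let $\mathcal B^n\subset\mathcal C^n$ consist of the curves that span at least two minimal disks. We must show that $\mathcal B^n$ is empty. By Corollary \ref{strict} all the disks in question are embedded, so each is determined by its image.

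The set $\mathcal B^n$ contains no plane curve. Indeed, a minimal disk spanning such a curve lies in its plane by the maximum principle. It is then holomorphic or antiholomorphic, and the argument principle shows that it is a Riemann map.

\begin{lemma}\label{clopen}
The set $\mathcal B^n$ is relatively open and closed in $\mathcal C^n$.
\end{lemma}

\begin{proof}
Let $F$ be a minimal disk spanning $\gamma\in\mathcal C^n$. Extend it to a smooth embedding of a slightly larger disk, with normal bundle $\nu$. For $\tilde\gamma$ near $\gamma$, choose an embedding $F_{\tilde\gamma}$ of the larger disk which maps $\partial B_1$ onto the image of $\tilde\gamma$, depends continuously on $\tilde\gamma$, and satisfies $F_\gamma=F$.

Let $s$ be a small $C^{2,\alpha}$ section of $\nu$ over $\overline{B_1}$ which vanishes on $\partial B_1$. Let $\mathcal H(\tilde\gamma,s)\in C^{0,\alpha}$ be the projection onto $\nu$ of the mean curvature vector of $F_{\tilde\gamma}+s$. Near $(\gamma,0)$, it vanishes exactly when $F_{\tilde\gamma}+s$ is minimal. The derivative $D_s\mathcal H(\gamma,0)$ is the Jacobi operator, which is invertible by Corollary \ref{strict} and Schauder theory. By the implicit function theorem, $\mathcal H(\tilde\gamma,s)=0$ has a unique small solution $s(\tilde\gamma)$, and $s(\tilde\gamma)\to0$ as $\tilde\gamma\to\gamma$. After conformal reparametrization, $F_{\tilde\gamma}+s(\tilde\gamma)$ is a minimal disk spanning $\tilde\gamma$. Applying this to two different disks shows that $\mathcal B^n$ is open.

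Now let $\gamma_j\in\mathcal B^n$ converge to $\gamma\in\mathcal C^n$, and let $F_j^1,F_j^2$ be different minimal disks spanning $\gamma_j$. By Theorem \ref{compact}, we may assume that they converge smoothly on $\overline{B_1}$ to minimal disks spanning $\gamma$. Suppose that $\gamma\notin\mathcal B^n$. Then the normalized limits are the same map $F$.

Use $(z,X)\mapsto F_{\gamma_j}(z)+X$, with $X\in\nu_z$ small, as tubular coordinates. The $z$-component of $F_j^i$ converges smoothly to the identity and maps $\partial B_1$ to itself. For large $j$ it is thus a diffeomorphism of $\overline{B_1}$. Hence $F_j^i$ is a reparametrization of $F_{\gamma_j}+s_j^i$, where $s_j^i$ vanishes on $\partial B_1$ and $s_j^i\to0$ in $C^{2,\alpha}$. Local uniqueness gives $s_j^1=s_j^2$, a contradiction. So $\mathcal B^n$ is closed.
\end{proof}

To deform a curve without increasing its total curvature, we use the linear heat equation.

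\begin{lemma}\label{heat}
Let $\gamma_t:\R/2\pi\mathbb Z\to\R^n$, $t\ge0$, be a smooth solution of $\partial_t\gamma=\partial_\theta^2\gamma$. If $\gamma_0$ and $\gamma_t$ are immersions, then $\TC(\gamma_t)\le\TC(\gamma_0)$.
\end{lemma}

\begin{proof}
The total curvature of an immersed closed curve $\gamma$ is $\pi$ times the average, over unit vectors $e$, of the number of sign changes of $\gamma'\cdot e$; see \cite{Mil}. For each $e$, the function $\gamma_t'\cdot e$ solves the heat equation. By Sturm's theorem (see \cite{An}), its number of sign changes does not increase with $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $\gamma\in\mathcal B^n$. We modify $\gamma$ three times.

First run the heat equation for a short time. By Lemmas \ref{clopen} and \ref{heat} the curve stays in $\mathcal B^n$, so we may assume that $\gamma$ is real analytic.

Next we make the total curvature strictly less than $4\pi$. On an open arc where $k>0$, use arclength as the parameter. Let $\mathbf t$ and $\mathbf n$ be the unit tangent and the principal normal, and put $W=\mathbf n'+k\mathbf t$. This vector is orthogonal to $\mathbf t$ and $\mathbf n$. A variation field $V$ supported in the arc changes $\mathbf t$ at the rate $V'-(V'\cdot\mathbf t)\mathbf t$. It therefore changes $\TC=\int|\mathbf t'|$ at the rate $-\int W\cdot V'$.

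If this rate vanishes for all $V$, then $W$ is constant, and differentiating $W\cdot\mathbf n=0$ gives $|W|^2=0$. Then $\mathbf t\wedge\mathbf n$ is constant, so the arc is planar. By analyticity the whole curve is planar, which is impossible. Hence some variation strictly decreases $\TC$, and by Lemma \ref{clopen} we may assume that $\gamma\in\mathcal B^n$ satisfies $\TC(\gamma)<4\pi$.

Finally we add two dimensions. Clearly $(\gamma,0)\in\mathcal B^{n+2}$. For small $\tau>0$, the curve $(\gamma(\theta),\tau e^{i\theta})$ in $\R^n\times\C$ still has total curvature less than $4\pi$, so it lies in $\mathcal B^{n+2}$. Translate $\gamma$ to have mean value zero, let $\gamma_t$ be its evolution under the heat equation, and set
\[
\beta_t(\theta)=\big(e^t\gamma_t(\theta),\,\tau e^{i\theta}\big),\qquad t\ge0 .
\]
Every $\beta_t$ is an embedding because of its last component. Since $e^{-t}\beta_t$ solves the heat equation, Lemma \ref{heat} gives $\beta_t\in\mathcal C^{n+2}$. As $t\to\infty$, the curve $\beta_t$ converges smoothly to the first Fourier mode of $\beta_0$, which is a nondegenerate ellipse. By Lemma \ref{clopen}, this ellipse lies in $\mathcal B^{n+2}$. That is impossible for a plane curve, and so $\mathcal B^n$ is empty.
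\end{proof}

\appendix

\section{Classical inequalities and compactness theorems}\label{app}

\subsection{The inequalities of Bandle and Hardy}

\begin{theorem}[\cite{Ba}, see also \cite{BdC2}]\label{bandle}
Consider a smooth metric on a closed disk with Gauss curvature at most one and area at most $A$, where $A<2\pi$. Its first Dirichlet eigenvalue is at least that of a cap of area $A$ in the unit sphere. The latter eigenvalue is greater than $2$.
\end{theorem}

\begin{lemma}\label{hardy}
Every $\psi\in W^{1,2}_0(B_1,\R^n)$ satisfies
\[
\sigma(\psi)\le\int_{B_1}|\psi|^2\,d\mu\le C\int_{B_1}|\nabla\psi|^2,\qquad\int_{B_1}|\psi|^4\,d\mu\le C\sigma(\psi)\int_{B_1}|\nabla\psi|^2 .
\]
\end{lemma}

\begin{proof}
The first statement follows from the M\"obius invariance of $\mu$ and Hardy's inequality. For the second, cover $B_1$ with bounded overlap by M\"obius images $\Omega_i$ of $B_{1/2}$. Ladyzhenskaya's inequality on $B_{1/2}$ and conformal invariance give
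\[
\int_{\Omega_i}|\psi|^4\,d\mu\le C\sigma(\psi)\Big(\int_{\Omega_i}|\nabla\psi|^2+\int_{\Omega_i}|\psi|^2\,d\mu\Big).
\]
Sum over $i$ and use the first statement.
\end{proof}

\subsection{Compactness and embeddedness}

\begin{theorem}[\cite{Be}, {\cite[Theorem I.5]{Ri}}]\label{weak}
If $v_j\to v$ weakly in $W^{1,2}(B_1,\cN)$ and $\Delta v_j-\II_{v_j}(\nabla v_j,\nabla v_j)\to0$ in $L^2_{loc}(B_1)$, then $v$ is weakly harmonic.
\end{theorem}

The next statement combines Hildebrandt's boundary regularity theorem and its a priori estimates with the isoperimetric inequality and the Courant--Lebesgue lemma.

\begin{theorem}[\cite{Hi}, see also \cite{St,DHT}]\label{compact}
A minimal disk spanning a smooth Jordan curve in $\R^n$ is smooth on $\overline{B_1}$. Let $\gamma_j\to\gamma$ in $C^\infty(\partial B_1,\R^n)$, where $\gamma_j$ and $\gamma$ are embeddings. Let $F_j$ be minimal disks spanning $\gamma_j$, normalized by $F_j(\zeta)=\gamma_j(\zeta)$ for $\zeta^3=1$. Then a subsequence converges in $C^\infty(\overline{B_1})$ to a minimal disk spanning $\gamma$.
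\end{theorem}

\begin{theorem}[\cite{EWW}]\label{EWWthm}
Let $\Gamma\subset\R^n$ be a smooth Jordan curve with $\TC(\Gamma)\le4\pi$. Then every compact branched minimal surface with boundary $\Gamma$ is free of branch points and is smoothly embedded up to and including the boundary.
\end{theorem}

\end{document}
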